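\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scriptB}{\mathcal{B}}
\newcommand{\scriptC}{\mathcal{C}}
\newcommand{\scriptH}{\mathcal{H}}
\newcommand{\scriptP}{\mathcal{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A spectral Blaschke--Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be an origin-symmetric convex body and let $p>-1$. We prove
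that the product of the $k$ largest singular values of the operator from
$L^2(K)$ to $L^2(K^\circ)$ with kernel $|x\cdot y|^p$, or its odd counterpart,
is maximized by ellipsoids for every $k$, and we characterize equality. The
Blaschke--Santal\'o inequality and Ball's second moment inequality are the
cases $p=0$ and $p=1$. We deduce sharp inequalities for the moment matrices of
$K$ and $K^\circ$ of every degree, and a comparison theorem for the spectrum of
a Schr\"odinger operator associated to the centro-affine metric.
\end{abstract}
\maketitle

\section{Introduction}

This article identifies the extremal bodies for the moments, of all orders, of
a symmetric convex body and its polar. Sharp inequalities for general symmetric
bodies were previously available for moments of order zero and two. We reach
all orders at once by assembling the moments into an integral operator and
comparing its singular values with those of the Euclidean ball.

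Let us first recall what is known. Throughout, $n\geq2$, $K\subset\R^n$ is an
origin-symmetric convex body,
$K^\circ:=\{y: x\cdot y\leq1\text{ for all }x\in K\}$ is its polar, and $B$ is
the Euclidean unit ball. The Blaschke--Santal\'o inequality \cite{Santalo}
states that $|K||K^\circ|\leq|B|^2$, with equality only for ellipsoids. In
1986, Ball \cite{Ball} conjectured that ellipsoids also maximize
$\int_K\int_{K^\circ}(x\cdot y)^2\,dy\,dx$, and he proved this for
unconditional bodies. The conjecture was recently confirmed by
B\"or\"oczky--Patsalos--Saroglou. The matrix formulation below and its
consequence for determinants are due to Li--Wan--Zhang.

\begin{theorem}[\cite{BPS,LWZ}]\label{T:known}
Let $M_1(K):=\int_Kxx^t\,dx$. Every eigenvalue of $M_1(K)M_1(K^\circ)$ is at
most $(|B|/(n+2))^2$. The trace and the determinant of this matrix are maximal
precisely when $K$ is an ellipsoid.
\end{theorem}

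These are the first two members of a natural sequence. For an integer $m\geq0$,
the moment matrix of degree $m$ is
\begin{equation}\label{E:def M}
M_m(K):=\Bigl(\tbinom m\alpha^{1/2}\tbinom m\beta^{1/2}
\int_Kx^{\alpha+\beta}\,dx\Bigr)_{|\alpha|=|\beta|=m}.
\end{equation}
It has size $N_m:=\binom{n+m-1}m$, and the spectrum of $M_m(K)M_m(K^\circ)$ is
invariant under linear changes of $K$. The results above leave open whether
this spectrum is extremal for ellipsoids when $m\geq2$. We have not seen the
question stated as a conjecture in this generality. The only earlier result
known to us concerns the trace, which equals
$\int_K\int_{K^\circ}(x\cdot y)^{2m}\,dy\,dx$; Faifman \cite{Faifman} showed
that ellipsoids maximize it among unconditional bodies. We answer the question
for all symmetric bodies, all $m$, and the whole spectrum.

Two features distinguish the case $m\geq2$. First, $M_m(B)$ is no longer a
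multiple of the identity, so a bound for the largest eigenvalue does not give a
sharp bound for the trace or the determinant. Second, the proofs in
\cite{Ball,BPS} apply the Pr\'ekopa--Leindler inequality to one monomial at a
time, while $M_m(K)$ has off-diagonal entries even when $K$ is unconditional.
Our argument uses neither partitions nor symmetrization. It treats the degree
as a complex variable.

For $p>-1$ and a parity $\eps\in\{0,1\}$, we write
$[t]^p_\eps:=|t|^p(\sgn t)^\eps$ and define
\begin{equation}\label{E:def C}
\scriptC_K^{p,\eps}:L^2(K)\to L^2(K^\circ),\qquad
\scriptC_K^{p,\eps}f(y):=\int_K[x\cdot y]^p_\eps\,f(x)\,dx.
\end{equation}
This operator is compact, and we let $s_1\geq s_2\geq\cdots$ denote its
singular values. They are unchanged when $K$ is replaced by a linear image. As
we will see in Section~\ref{S:family}, the nonzero singular values for the ball
are the nonzero numbers among $\frac{n|B|}{n+2p}|\lambda_\ell(p)|$, where
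$\ell\geq0$, $\ell\equiv\eps\pmod2$, and
\begin{equation}\label{E:def lambda}
\lambda_\ell(p):=\frac{\Gamma(\frac n2)\,\Gamma(p+1)}
{2^p\,\Gamma(\frac{p-\ell}2+1)\,\Gamma(\frac{p+\ell+n}2)}.
\end{equation}
Each is repeated according to the dimension of the space of spherical harmonics
of degree $\ell$.

\begin{theorem}[\textbf{Main result}]\label{T:main}
Let $p>-1$, $\eps\in\{0,1\}$, and $k\geq1$. For every origin-symmetric convex
body $K\subset\R^n$,
\begin{equation}\label{E:main}
\prod_{j=1}^ks_j(\scriptC_K^{p,\eps})\leq\prod_{j=1}^ks_j(\scriptC_B^{p,\eps}).
\end{equation}
If the right side is nonzero, then equality holds if and only if $K$ is an
ellipsoid.
\end{theorem}

The right side vanishes only when the kernel is a polynomial $(x\cdot y)^m$ and
$k>N_m$. The case $(p,\eps,k)=(0,0,1)$ is the Blaschke--Santal\'o inequality,
and $(p,\eps)=(1,1)$ is Theorem~\ref{T:known}. We use neither of them in the
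proof.

To state some consequences, we recall the homogeneous transfinite diameter
\[
\delta(K):=\lim_{m\to\infty}\ \max_{x_1,\ldots,x_{N_m}\in K}
\bigl|\det(x_i^\alpha)_{i\leq N_m,\,|\alpha|=m}\bigr|^{\frac1{mN_m}}.
\]
The limit exists for every compact set, by \cite{Jed}.

\begin{corollary}\label{C:moments}
Let $K\subset\R^n$ be an origin-symmetric convex body.
\begin{enumerate}[\rm(i)]
\item For $p>-1$ and $\eps\in\{0,1\}$, every unitarily invariant norm of
$\scriptC_K^{p,\eps}$ is at most that of $\scriptC_B^{p,\eps}$. For each $r>0$,
we have $\sum_js_j(\scriptC_K^{p,\eps})^r\leq\sum_js_j(\scriptC_B^{p,\eps})^r$.
If the right side is finite, equality holds only for ellipsoids.
\item For $m\geq0$ and $1\leq k\leq N_m$, the product of the $k$ largest
eigenvalues of $M_m(K)M_m(K^\circ)$ is maximal precisely for ellipsoids. In
particular,
\begin{equation}\label{E:det}
\det M_m(K)\,\det M_m(K^\circ)\leq(\det M_m(B))^2.
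\end{equation}
\item $\delta(K)\,\delta(K^\circ)\leq\delta(B)^2$.
\end{enumerate}
\end{corollary}

The method also applies at the two ends of the range of $p$. The exponent
$p=-1$ corresponds to the spherical Radon transform $R$, which averages a
function over great subspheres. Let $\rho_K$ and $h_K$ denote the radial and
support functions of $K$, and let $\sigma$ be the uniform probability measure
on $S^{n-1}$.

\begin{corollary}\label{C:Radon}
Let $n\geq3$. For every even $\phi\in L^2(\sigma)$,
\[
\int|R\phi|^2\,h_K^{2-n}\,d\sigma\leq\int|\phi|^2\rho_K^{2-n}\,d\sigma.
\]
If $\int\phi\rho_K\,d\sigma=0$, the right side may be divided by $(n-1)^2$.
Both constants are attained for the ball.
\end{corollary}

The limit $p\to\infty$ leads to differential geometry. Suppose that
$\Sigma:=\partial K$ is smooth, with positive Gauss curvature. For
$x\in\Sigma$, let $x^*\in\partial K^\circ$ be the point with $x\cdot x^*=1$. In
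local coordinates, the centro-affine metric $g$ and the cubic form $A$ are
defined by
\begin{equation}\label{E:Gauss}
g_{ij}:=\partial_ix\cdot\partial_jx^*,\qquad
\partial_i\partial_jx=(\Gamma_{ij}^l+A_{ij}^l)\,\partial_lx-g_{ij}\,x,
\end{equation}
where $\Gamma^l_{ij}$ are the Christoffel symbols of $g$. We set
$T_i:=A_{ij}^j$ and, with norms taken in the metric $g$,
\[
L_K:=-\Delta_g+\tfrac13|A|^2-\tfrac14|T|^2.
\]
Let $\mu_1^\eps(K)\leq\mu_2^\eps(K)\leq\cdots$ be the eigenvalues of $L_K$ on
functions of parity $\eps$. The operator $-L_B$ is the Laplacian of the round
sphere.

\begin{theorem}[\textbf{Eigenvalue comparison}]\label{T:spectrum}
Let $K$ be an origin-symmetric convex body whose boundary is smooth and has
positive Gauss curvature. For $\eps\in\{0,1\}$ and $k\geq1$,
\[
\sum_{j=1}^k\mu_j^\eps(K)\geq\sum_{j=1}^k\mu_j^\eps(B),
\]
with equality if and only if $K$ is an ellipsoid. Consequently,
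$\tr e^{-tL_K}\leq\tr e^{-tL_B}$ for all $t>0$.
\end{theorem}

As $t\searrow0$, the last inequality reduces to the centro-affine isoperimetric
inequality $\mathrm{vol}_g(\Sigma)\leq n|B|$ (see \cite{Lutwak}). The closest
earlier spectral result is due to E.~Milman \cite{Milman}, who proved that
ellipsoids maximize the first nontrivial even eigenvalue of a different
operator, that of Hilbert--Brunn--Minkowski.

Our results compare partial products and partial sums. We do not claim that
\eqref{E:main} holds factor by factor, and we say nothing about the reverse,
Mahler-type inequalities conjectured in \cite{LWZ}.

\section{Outline of the proof}

In Section~\ref{S:family}, we pass to polar coordinates and normalize
$\scriptC_K^{p,\eps}$ by the largest singular value for the ball. This yields
an operator $\Theta(p)$ on the sphere, which extends holomorphically to the
half-plane $\re p>-\frac n2$. On the boundary line $\Theta(p)$ is unitary,
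whatever the body. On the positive real axis it grows at most polynomially,
because $|x\cdot y|\leq1$ on $K\times K^\circ$. The Phragm\'en--Lindel\"of
principle then makes $\Theta(p)$ a contraction throughout the half-plane
(Proposition~\ref{P:contraction}). This is the case $k=1$ of \eqref{E:main}.

In Section~\ref{S:zeros}, we treat all $k$. When the kernel is a polynomial,
$\Theta(p)$ has finite rank, and this forces zeros on each of its $k\times k$
minors. The Blaschke product with these zeros turns out to be exactly the
product of the first $k$ eigenvalues for the ball, so the Schwarz lemma gives
the sharp bound (Proposition~\ref{P:Schwarz}).

In Section~\ref{S:equality}, we show that equality produces a function that
lies in the range of $\Theta(m)$ for all large $m$ of the right parity. This is
only possible if $h_K^2$ is a polynomial.

The corollaries are proved in Section~\ref{S:corollaries}. In
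Section~\ref{S:infinity}, we obtain Theorem~\ref{T:spectrum} by expanding
$\Theta(p)$ to first order at $p=\infty$.

Several ingredients are classical. The unitarity of the normalized cosine
transform on the line $\re p=-\frac n2$ is an instance of the theory of
intertwining operators of Knapp--Stein \cite{KnappStein}; see \cite{OP}. Our
use of an analytic family is in the spirit of Stein's interpolation theorem
\cite{Stein}. The idea of combining a bound on a vertical line with a support
condition through the Phragm\'en--Lindel\"of principle appears in the work of
Coulhon--Sikora \cite{CS} on heat kernels. A different Fourier analytic proof
of the Blaschke--Santal\'o inequality, based on Paley--Wiener functions, was
given by Bianchi--Kelly \cite{BK}.

\subsection*{Notation}
The body $K$ and the parity $\eps$ are fixed, and implicit constants may depend
on $n$ and $K$. We write $\rho:=\rho_K$ and $\rho_*:=\rho_{K^\circ}=1/h_K$, so
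that
\begin{equation}\label{E:polarity}
\rho(u)\rho_*(v)\,|u\cdot v|\leq1,\qquad u,v\in S^{n-1}.
\end{equation}
We denote by $L^2_\eps$ the space of $f\in L^2(\sigma)$ with
$f(-u)=(-1)^\eps f(u)$, by $\scriptH_\ell$ the spherical harmonics of degree
$\ell$, and by $\scriptP_m$ the homogeneous polynomials of degree $m$. The
symbol $\ell\equiv\eps$ means that $\ell$ is a nonnegative integer congruent to
$\eps$ modulo $2$. On the sphere,
$\scriptP_m=\bigoplus_{\ell\leq m,\,\ell\equiv\eps}\scriptH_\ell$ when
$m\equiv\eps$, and this space has dimension $N_m$. Finally,
$\Omega:=\{p\in\C:\re p>-\frac n2\}$.

\section{An analytic family of contractions}\label{S:family}

Our first task is to continue $\scriptC_K^{p,\eps}$ to complex $p$. We start
from the operator on the sphere,
\[
C^pf(v):=\int[u\cdot v]_\eps^p\,f(u)\,d\sigma(u),\qquad p>-1.
\]
It is bounded on $L^2(\sigma)$ by Schur's test, and it annihilates functions of
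parity $1-\eps$. The following formula is well known; we include the short
computation.

\begin{lemma}\label{L:multipliers}
If $\ell\equiv\eps$, then $C^p$ acts on $\scriptH_\ell$ as multiplication by
$\lambda_\ell(p)$.
\end{lemma}

\begin{proof}
By the Funk--Hecke theorem (see \cite{Groemer}), the multiplier is
\[
\frac{2\,\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n-1}2)}
\int_0^1t^pP_\ell(t)(1-t^2)^{\frac{n-3}2}\,dt,
\]
where $P_\ell$ is given by Rodrigues' formula,
\[
P_\ell(t)(1-t^2)^{\frac{n-3}2}
=\frac{(-1)^\ell\,\Gamma(\frac{n-1}2)}{2^\ell\,\Gamma(\ell+\frac{n-1}2)}
\frac{d^\ell}{dt^\ell}(1-t^2)^{\ell+\frac{n-3}2}.
\]
For $p>\ell$, we integrate by parts $\ell$ times and evaluate a beta integral.
The multiplier becomes
\[
\frac{\Gamma(\frac n2)\,\Gamma(p+1)}
{\sqrt\pi\,2^\ell\,\Gamma(\frac{p+\ell+n}2)}\cdot
\frac{\Gamma(\frac{p-\ell+1}2)}{\Gamma(p-\ell+1)},
\]
which is \eqref{E:def lambda} by the duplication formula. Both sides are
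analytic in $p>-1$.
\end{proof}

By \eqref{E:def lambda}, $\lambda_\eps(p)>0$ for $p>-1$, and
$\lambda_\ell=\lambda_\eps\beta_\ell$ for $\ell\equiv\eps$, where
\begin{equation}\label{E:def beta}
\beta_\ell(p):=\prod_{m<\ell,\ m\equiv\eps}b_m(p),\qquad
b_m(p):=\frac{p-m}{p+m+n}.
\end{equation}
The points $m$ and $-m-n$ are mirror images in $\partial\Omega$. Thus $b_m$ is
the Blaschke factor of $\Omega$ vanishing at $m$: we have $|b_m|<1$ in $\Omega$
and $|b_m|=1$ on $\partial\Omega$. For $p\in\Omega$,
\[
1-|b_m(p)|^2=\frac{(2m+n)(2\re p+n)}{|p+m+n|^2}
\]
is not summable in $m\equiv\eps$, so $|\beta_\ell(p)|$ decreases to $0$ as
$\ell\to\infty$.

For $p\in\overline\Omega$, let $S(p)$ be the operator on $L^2_\eps$ that
multiplies $\scriptH_\ell$ by $\beta_\ell(p)$, and define
\begin{equation}\label{E:def Theta}
\Theta(p)f:=\rho_*^{\,p+\frac n2}\,S(p)\bigl(\rho^{\,p+\frac n2}f\bigr),
\qquad f\in L^2_\eps.
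\end{equation}
Since $\rho$ and $\rho_*$ are even, positive and continuous, $\Theta(p)$ is a
bounded operator on $L^2_\eps$, and it is compact for $p\in\Omega$. The
expansion of $S(p)f$ in spherical harmonics converges in $L^2$ uniformly in
$p\in\overline\Omega$. Hence $p\mapsto\Theta(p)f$ is continuous on
$\overline\Omega$ and holomorphic in $\Omega$.

\begin{lemma}\label{L:polar coordinates}
For $p>-1$, the operator $\scriptC_K^{p,\eps}$ is compact, and
\[
s_j(\scriptC_K^{p,\eps})=\frac{n|B|\,\lambda_\eps(p)}{n+2p}\,s_j(\Theta(p)),
\qquad j\geq1.
\]
\end{lemma}

\begin{proof}
Write $x=r\rho(u)u$, so that $dx=n|B|\rho(u)^nr^{n-1}\,dr\,d\sigma(u)$. The map
$f\mapsto(n|B|\rho(u)^n)^{1/2}f(r\rho(u)u)$ is unitary from $L^2(K)$ onto
$L^2((0,1);r^{n-1}dr)\otimes L^2(\sigma)$, and likewise for $K^\circ$. Under
these maps, $\scriptC_K^{p,\eps}$ becomes
\[
n|B|\;Q\otimes\bigl(\rho_*^{\,p+\frac n2}\,C^p\,\rho^{\,p+\frac n2}\bigr),
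\]
where $Q$ has kernel $(rr')^p$. As $n+2p>0$, the operator $Q$ has rank one and
norm $(n+2p)^{-1}$. By Lemma~\ref{L:multipliers}, the second factor equals
$\lambda_\eps(p)\Theta(p)$ on $L^2_\eps$, and it vanishes on $L^2_{1-\eps}$.
\end{proof}

We will use the Phragm\'en--Lindel\"of principle in the following standard
form.

\begin{lemma}\label{L:PL}
Let $\Phi$ be continuous on $\overline\Omega$ and holomorphic in $\Omega$, with
$|\Phi(p)|\leq Ce^{C|p|}$ for some $C$. If $|\Phi|\leq1$ on $\partial\Omega$
and $\Phi$ grows at most polynomially on the positive real axis, then
$|\Phi|\leq1$ on $\overline\Omega$.
\end{lemma}

\begin{proof}
For $\eta>0$, set $\Phi_\eta(p):=e^{-\eta(p+n/2)}\Phi(p)$. The real axis cuts
$\Omega$ into two quadrants. The function $\Phi_\eta$ is of exponential type
and is bounded on the sides of each quadrant, so it is bounded in each. A
bounded holomorphic function on a half-plane is bounded by its supremum on the
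boundary, whence $|\Phi_\eta|\leq1$. Now let $\eta\searrow0$.
\end{proof}

\begin{proposition}\label{P:contraction}
The operator $\Theta(p)$ is unitary for $p\in\partial\Omega$, and
$\|\Theta(p)\|\leq1$ for all $p\in\overline\Omega$.
\end{proposition}

\begin{proof}
On $\partial\Omega$, the exponent $p+\frac n2$ is purely imaginary and
$|\beta_\ell(p)|=1$, so all three factors in \eqref{E:def Theta} are unitary.
With $M:=\max\rho\cdot\max\rho_*$, the bound $\|S(p)\|\leq1$ gives
\[
\|\Theta(p)\|\leq M^{\re p+\frac n2},\qquad p\in\overline\Omega.
\]
For real $p\geq0$, we can do much better. Then $\Theta(p)$ has the kernel
\begin{equation}\label{E:kernel}
\lambda_\eps(p)^{-1}\bigl(\rho(u)\rho_*(v)\bigr)^{\frac n2}
\bigl[\rho(u)\rho_*(v)\,u\cdot v\bigr]_\eps^p,
\end{equation}
which is bounded by $M^{n/2}/\lambda_\eps(p)$, thanks to \eqref{E:polarity}.
Stirling's formula in \eqref{E:def lambda} then yields
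$\|\Theta(p)\|\lesssim(1+p)^{(n-1)/2}$. It remains to apply Lemma~\ref{L:PL} to
$\langle\Theta(p)f,g\rangle$, for unit vectors $f,g\in L^2_\eps$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}: The upper bound}\label{S:zeros}

Proposition~\ref{P:contraction} controls only the largest singular value. To
control the others, we use the degeneracy of $\Theta$ at the integers. If
$m\equiv\eps$, then \eqref{E:def beta} shows that $\beta_\ell(m)=0$ exactly
when $\ell>m$. Therefore
\begin{equation}\label{E:range}
\operatorname{Ran}\Theta(m)=\rho_*^{\,m+\frac n2}\,\scriptP_m,\qquad
\operatorname{rank}\Theta(m)=N_m.
\end{equation}
Since $N_m$ increases strictly to infinity, we may define a finite Blaschke
product
\[
\scriptB_k(p):=\prod_{m\equiv\eps}b_m(p)^{(k-N_m)_+}.
\]

\begin{lemma}\label{L:ball}
List the eigenvalues $\beta_\ell(p)$ of $S(p)$, with multiplicity, in order of
increasing $\ell$. The product of the first $k$ of them is $\scriptB_k(p)$. In
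particular, $\prod_{j\leq k}s_j(S(p))=|\scriptB_k(p)|$ for $p\in\Omega$.
\end{lemma}

\begin{proof}
The factor $b_m$ occurs once in $\beta_\ell$ if $\ell>m$, and not at all
otherwise. Exactly $N_m$ eigenvalues have $\ell\leq m$, so $(k-N_m)_+$ of the
first $k$ have $\ell>m$. The second assertion follows because $|\beta_\ell(p)|$
is nonincreasing in $\ell$.
\end{proof}

Given two orthonormal systems $f_1,\ldots,f_k$ and $g_1,\ldots,g_k$ in
$L^2_\eps$, we set
\begin{equation}\label{E:def D}
G(p):=\bigl(\langle\Theta(p)f_j,g_i\rangle\bigr)_{i,j=1}^k,\qquad
D(p):=\det G(p).
\end{equation}

\begin{proposition}\label{P:Schwarz}
The quotient $D/\scriptB_k$ is continuous on $\overline\Omega$ and holomorphic
in $\Omega$, and its modulus is at most $1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:contraction}, $G(p)$ is a contraction, so $|D|\leq1$. Let
$m\equiv\eps$ with $N_m<k$. By \eqref{E:range}, $G(m)$ has rank at most $N_m$.
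After multiplying $G$ on the right by a constant invertible matrix, we may
assume that $k-N_m$ of its columns vanish at $m$. Hence $D$ vanishes at $m$ to
order at least $k-N_m$. It follows that $D/\scriptB_k$ is holomorphic in
$\Omega$ and continuous on $\overline\Omega$. It is bounded, since
$\scriptB_k(p)\to1$ as $p\to\infty$, and its modulus is at most $1$ on
$\partial\Omega$, where $|\scriptB_k|=1$. Lemma~\ref{L:PL} completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{E:main}]
Fix $p>-1$. As $\Theta(p)$ is compact, its singular value decomposition
provides orthonormal systems for which
\begin{equation}\label{E:SVD}
|D(p)|=\prod_{j=1}^ks_j(\Theta(p)).
\end{equation}
By Proposition~\ref{P:Schwarz} and Lemma~\ref{L:ball}, this is at most
$|\scriptB_k(p)|=\prod_{j\leq k}s_j(S(p))$. For $K=B$ we have $\Theta=S$, so
\eqref{E:main} follows from Lemma~\ref{L:polar coordinates}.
\end{proof}

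\section{Rigidity in the case of equality}\label{S:equality}

Ellipsoids give equality in \eqref{E:main}, by linear invariance. In view of
\eqref{E:SVD}, the converse is contained in the next proposition, which
therefore finishes the proof of Theorem~\ref{T:main}.

\begin{proposition}\label{P:rigidity}
Let $D$ be as in \eqref{E:def D}. If $|D/\scriptB_k|=1$ at some point of
$\Omega$, then $K$ is an ellipsoid.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:Schwarz} and the maximum principle, $|D|=|\scriptB_k|$ on
all of $\overline\Omega$. Let $W$ and $W'$ be the spans of the $f_j$ and of the
$g_j$, respectively.

We claim that $\Theta(p)W\subseteq W'$ for every $p\in\overline\Omega$. For
$p\in\partial\Omega$, the matrix $G(p)$ is a contraction whose determinant has
modulus $1$, so it is unitary. Thus, for $f\in W$, the projection of
$\Theta(p)f$ onto $W'$ has norm $\|f\|=\|\Theta(p)f\|$, and so
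$\Theta(p)f\in W'$. Now let $f\in W$ and $g\perp W'$. The bounded holomorphic
function $\langle\Theta(p)f,g\rangle$ vanishes on $\partial\Omega$, and hence
identically. This proves the claim.

Choose $m_0\equiv\eps$ with $N_{m_0}\geq k$, and let $m=m_0+2j$ with $j\geq0$.
Then $\scriptB_k(m)\neq0$, so $G(m)$ is invertible and $\Theta(m)W=W'$. By
\eqref{E:range}, there are polynomials $Q_j\in\scriptP_{m_0+2j}$ with
\[
g_1=\rho_*^{\,m_0+2j+\frac n2}\,Q_j,\qquad j\geq0,
\]
almost everywhere on the sphere, and $Q_0\neq0$. Since $\rho_*=1/h_K$,
continuity and homogeneity give
\[
Q_j=Q_0\,h_K^{2j}\quad\text{on }\R^n,\qquad j\geq0.
\]
Write $Q_1/Q_0=P/Q$ in lowest terms. Then $Q_jQ^j=Q_0P^j$, so $Q^j$ divides
$Q_0$ for every $j$. This forces $Q$ to be constant. Hence $h_K^2$ agrees with
a polynomial on the dense set $\{Q_0\neq0\}$, and therefore everywhere. Being
homogeneous of degree $2$ and positive away from the origin, it is a positive
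definite quadratic form.
\end{proof}

\section{Moment matrices and the Radon transform}\label{S:corollaries}

In this section we prove the two corollaries. The passage from products to sums
is Weyl's classical argument, which we reproduce in order to keep track of
equality.

\begin{lemma}\label{L:Weyl}
Let $(a_j)$ and $(c_j)$ be nonincreasing sequences tending to $0$, with
$a_1>0$, such that $\prod_{j\leq k}a_j\leq\prod_{j\leq k}c_j$ for all $k$. Then
$\sum_{j\leq k}a_j^r\leq\sum_{j\leq k}c_j^r$ for all $k$ and $r>0$. If the
hypothesis is strict whenever its right side is nonzero, and
$\sum_jc_j^r<\infty$, then $\sum_ja_j^r<\sum_jc_j^r$.
\end{lemma}

\begin{proof}
It suffices to consider $k$ with $a_k>0$. Then $c_k>0$, and
$\Delta_i:=\sum_{j\leq i}\log(c_j/a_j)\geq0$ for $i\leq k$. Using
$c^r-a^r\geq ra^r\log(c/a)$ and summing by parts,
\[
\sum_{j\leq k}(c_j^r-a_j^r)\geq r\sum_{i\leq k}(a_i^r-a_{i+1}^r)\Delta_i\geq0.
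\]
In the strict case every $\Delta_i$ is positive. Since $a_i>a_{i+1}$ for some
$i$, the middle expression then stays above a positive constant as $k$
increases to the number (possibly infinite) of nonzero $a_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:moments}]
The assertion about sums of powers in (i) follows from Theorem~\ref{T:main} and
Lemma~\ref{L:Weyl}. Taking $r=1$ in the lemma shows that the sum of the $k$
largest singular values is maximal for the ball, for every $k$. By Ky Fan's
dominance principle (see \cite[Chapter~1]{Simon}), the same is true of every
unitarily invariant norm.

For (ii), choose $\eps$ with $m\equiv\eps$, and define
$E_K:\C^{N_m}\to L^2(K)$ by
$E_Kc:=\sum_{|\alpha|=m}c_\alpha\binom m\alpha^{1/2}x^\alpha$. Then
$E_K^*E_K=M_m(K)$, and the multinomial theorem gives
$\scriptC_K^{m,\eps}=E_{K^\circ}E_K^*$. Hence the squares of the nonzero
singular values of $\scriptC_K^{m,\eps}$ are the eigenvalues of
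$M_m(K)M_m(K^\circ)$, and Theorem~\ref{T:main} applies.

For (iii), put $N:=N_m$, $V(x_1,\ldots,x_N):=\det(x_i^\alpha)$, and
$\kappa_m:=\prod_{|\alpha|=m}\binom m\alpha$. Expanding the determinants,
\[
\det M_m(K)=\frac{\kappa_m}{N!}\int_{K^N}V^2.
\]
Markov's inequality for convex bodies \cite{Wilhelmsen} states that
$\max_K|\nabla Q|\lesssim m^2\max_K|Q|$ for polynomials $Q$ of degree at most
$m$. Thus $|Q|\geq\frac12\max_K|Q|$ on a homothetic copy of $K$, contained in
$K$, of ratio comparable to $m^{-2}$. It follows that
$\max_KQ^2\leq Cm^{2n}\int_KQ^2$. Applying this in each of the $N$ variables,
\[
(Cm^{2n})^{-N}\max_{K^N}V^2\leq\int_{K^N}V^2\leq|K|^N\max_{K^N}V^2.
\]
Since $\log N!=o(mN)$, we conclude that
$(\kappa_m^{-1}\det M_m(K))^{1/(2mN)}\to\delta(K)$. Now (iii) follows from
\eqref{E:det}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Radon}]
Take $\eps=0$, and note that $-1\in\Omega$ because $n\geq3$. The transform $R$
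acts on $\scriptH_\ell$, $\ell$ even, as multiplication by
\[
P_\ell(0)=(-1)^{\ell/2}\frac{1\cdot3\cdots(\ell-1)}{(n-1)(n+1)\cdots(n+\ell-3)}
=\beta_\ell(-1)
\]
(see \cite{Groemer}), so $S(-1)=R$. With $f:=\rho^{1-\frac n2}\phi$, the first
inequality reads $\|\Theta(-1)f\|\leq\|f\|$, which is
Proposition~\ref{P:contraction}. If $\int\phi\rho\,d\sigma=0$, then
$\Theta(0)f=0$. Lemma~\ref{L:PL}, applied to
$\langle\Theta(p)f,g\rangle/b_0(p)$ with $f$ and $g$ normalized, gives
\[
\|\Theta(-1)f\|\leq|b_0(-1)|\,\|f\|=\frac{\|f\|}{n-1}.
\]
For the ball, equality holds when $\phi\in\scriptH_0$ and when
$\phi\in\scriptH_2$, respectively.
\end{proof}

\section{Proof of Theorem~\ref{T:spectrum}: The limit of large exponents}
\label{S:infinity}

We now assume that $\Sigma=\partial K$ is smooth with positive Gauss curvature,
and we write $d:=n-1$. We need two standard facts from centro-affine geometry
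(see \cite{NS}): the tensor $A_{ijl}$ is totally symmetric, and the scalar
curvature of $g$ is
\begin{equation}\label{E:scal}
\Scal=d(d-1)+|A|^2-|T|^2.
\end{equation}

The cone measures of $K$ and $K^\circ$ are, in local coordinates $w$ on
$\Sigma$,
\[
|\det(x,\partial_1x,\ldots,\partial_dx)|\,dw\qquad\text{and}\qquad
|\det(x^*,\partial_1x^*,\ldots,\partial_dx^*)|\,dw.
\]
Under radial projection of $x$ and of $x^*$, they become $n|B|\rho^n\,d\sigma$
and $n|B|\rho_*^n\,d\sigma$. Since $x\cdot x^*=1$ and
$\partial_ix\cdot x^*=x\cdot\partial_ix^*=0$, the product of the two
determinants is $\det(g_{ij})$. The cone measures therefore have the form
$e^\tau dv$ and $e^{-\tau}dv$, where $dv$ is the volume of $g$ and $\tau$ is
smooth and even. Differentiating the first determinant with the help of
\eqref{E:Gauss} shows that $d\tau=T$.

It follows from \eqref{E:kernel} that there are unitary maps $U,U_*$ from
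$L^2_\eps$ onto the functions of parity $\eps$ in $L^2(\Sigma;dv)$, independent
of $p$, such that for $p\geq0$,
\begin{equation}\label{E:transplant}
U_*\Theta(p)U^{-1}=\frac{I_p}{n|B|\,\lambda_\eps(p)},\qquad
I_pf(x):=e^{-\frac{\tau(x)}2}\int_\Sigma[z\cdot x^*]^p_\eps\,
e^{\frac{\tau(z)}2}f(z)\,dv(z).
\end{equation}
Namely, $UF(x):=(n|B|\rho^n)^{-1/2}F\,e^{\tau(x)/2}$, with $\rho$ and $F$
evaluated at $x/|x|$. The map $U_*$ is defined in the same way from $\rho_*$,
$x^*$, and $-\tau$.

\begin{lemma}\label{L:Laplace}
If $f$ is smooth and has parity $\eps$, then, uniformly on $\Sigma$ as
$p\to\infty$,
\[
I_pf=2\Bigl(\frac{2\pi}p\Bigr)^{\frac d2}
\Bigl(f-\frac1{2p}L_Kf-\frac{d^2}{4p}f+O(p^{-2})\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $x\in\Sigma$. By strict convexity, only neighborhoods of $z=\pm x$
contribute, up to an exponentially small error. By parity, the two
contributions are equal.

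We first expand the phase in normal coordinates $z=\exp_x\xi$. Let $c(t)$ be
the geodesic with initial velocity $\xi$, viewed as a curve in $\R^n$. For a
tangent field $Z$ along $c$, equation \eqref{E:Gauss} reads
\[
\tfrac d{dt}Z=D_tZ+A(c',Z)-g(c',Z)\,c,
\]
where $D_t$ is the covariant derivative. With $a:=A(c',c')$, this gives
\[
c''=a-|\xi|^2c,\qquad
c'''=\bigl(D_ta+A(c',a)-|\xi|^2c'\bigr)-g(c',a)\,c.
\]
Differentiating once more and pairing with $x^*$ at $t=0$, we find
\[
z\cdot x^*=1-\tfrac12|\xi|^2-\tfrac16A(\xi^3)
+\tfrac1{24}\bigl(|\xi|^4-2\nabla A(\xi^4)-|A(\xi,\xi)|^2\bigr)+O(|\xi|^5).
\]
Here $A(\xi^3):=A_{ijl}\xi^i\xi^j\xi^l$, and $\nabla A(\xi^4)$ is defined
similarly. Thus $-\log(z\cdot x^*)=\frac12|\xi|^2+F_3+F_4+O(|\xi|^5)$, where
\[
F_3:=\tfrac16A(\xi^3),\qquad
F_4:=\tfrac1{24}\bigl(2|\xi|^4+2\nabla A(\xi^4)+|A(\xi,\xi)|^2\bigr).
\]
In the same coordinates, $dv=(1-\frac16\Ric(\xi,\xi)+O(|\xi|^3))\,d\xi$.

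Put $\psi:=e^{\tau/2}f$, and let $\E$ denote the expectation for a standard
Gaussian vector $\xi$. By Laplace's method, the integral over a neighborhood of
$x$ equals $(2\pi/p)^{d/2}(\psi+p^{-1}J+O(p^{-2}))$, where
\[
J:=\tfrac12\Delta_g\psi-\E[F_3\,d\psi(\xi)]
+\bigl(\tfrac12\E F_3^2-\E F_4-\tfrac16\Scal\bigr)\psi.
\]
The terms of half-integer order are odd in $\xi$ and drop out. Wick's formula
gives
\begin{gather*}
\E[F_3\,d\psi(\xi)]=\tfrac12\langle T,d\psi\rangle,\qquad
\E F_3^2=\tfrac14|T|^2+\tfrac16|A|^2,\\
\E F_4=\tfrac1{12}d(d+2)+\tfrac14\dv T+\tfrac1{24}|T|^2+\tfrac1{12}|A|^2.
\end{gather*}
Moreover, since $d\tau=T$,
\[
e^{-\tau/2}\bigl(\Delta_g\psi-\langle T,d\psi\rangle\bigr)
=\Delta_gf+\bigl(\tfrac12\dv T-\tfrac14|T|^2\bigr)f.
\]
The divergence terms cancel, and \eqref{E:scal} yields
\[
e^{-\tau/2}J=\tfrac12\Delta_gf
-\bigl(\tfrac16\Scal+\tfrac1{24}|T|^2+\tfrac1{12}d(d+2)\bigr)f
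=-\tfrac12L_Kf-\tfrac{d^2}4f.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:spectrum}]
We first apply Lemma~\ref{L:Laplace} to the ball and a nonzero
$f\in\scriptH_\eps$. Then $\Theta(p)f=f$ and $L_Bf=\eps df$, so
\[
n|B|\,\lambda_\eps(p)=2\Bigl(\frac{2\pi}p\Bigr)^{\frac d2}
\Bigl(1-\frac{\eps d}{2p}-\frac{d^2}{4p}+O(p^{-2})\Bigr).
\]
Returning to $K$ and \eqref{E:transplant}, we obtain, for smooth $f$ of parity
$\eps$,
\begin{equation}\label{E:first order}
U_*\Theta(p)U^{-1}f=f-\frac1{2p}(L_K-\eps d)f+O(p^{-2}).
\end{equation}
Let $e_1,\ldots,e_k$ be orthonormal eigenfunctions of $L_K$ of parity $\eps$,
with eigenvalues $\mu_1^\eps(K),\ldots,\mu_k^\eps(K)$. Define $D$ by
\eqref{E:def D}, with $f_j:=U^{-1}e_j$ and $g_j:=U_*^{-1}e_j$. By
\eqref{E:first order},
\[
D(p)=1-\frac1{2p}\sum_{j=1}^k\bigl(\mu_j^\eps(K)-\eps d\bigr)+O(p^{-2}).
\]
For the ball, the same construction produces $\scriptB_k$, by
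Lemma~\ref{L:ball}. Hence
\begin{equation}\label{E:quotient}
\frac{D(p)}{\scriptB_k(p)}
=1-\frac1{2p}\sum_{j=1}^k\bigl(\mu_j^\eps(K)-\mu_j^\eps(B)\bigr)+O(p^{-2}),
\qquad p\to+\infty.
\end{equation}
By Proposition~\ref{P:Schwarz}, the sum in \eqref{E:quotient} is nonnegative.

Suppose that this sum is zero. The function $H:=1-\re(D/\scriptB_k)$ is
nonnegative and harmonic in $\Omega$, so Harnack's inequality gives
$H(p)\geq\frac n{2p+n}H(0)$ for $p\geq0$. On the other hand, $H(p)=O(p^{-2})$
by \eqref{E:quotient}. Thus $H(0)=0$, which means that $D/\scriptB_k=1$ at
$p=0$. By Proposition~\ref{P:rigidity}, $K$ is an ellipsoid. Conversely, $g$
and $A$ are invariant under linear maps, so ellipsoids give equality.

Finally, we apply Lemma~\ref{L:Weyl} with $a_j=e^{-\mu_j^\eps(K)}$,
$c_j=e^{-\mu_j^\eps(B)}$, and $r=t$. Adding the results for the two parities
gives the inequality for the heat traces.
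\end{proof}

\end{document}
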